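\documentclass{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\zone}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\AC}{\mathsf{AC}^0}
\newcommand{\IP}{\mathsf{IP}}
\newcommand{\AND}{\mathsf{AND}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\eps}{\varepsilon}

\title{Lifting to Constant-Depth Circuits of Parities Via 2-Adic Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a lifting theorem, with constant-size gadgets, for $\AC\circ\oplus$: constant-depth circuits whose inputs are arbitrary parities. Let $g$ be any gadget that is not affine over $\F_2$, for example a stifled gadget in the sense of Chattopadhyay, Mande, Sanyal and Sherif. If $f\circ g$ has a small $\AC\circ\oplus$ circuit, then $f$ obeys a Linial--Mansour--Nisan bound on its Fourier tail. For stifled $g$, depth-$\Delta$ circuits of parities for $f\circ g$ need size $2^{\Omega(\Inf(f)^{1/(4\Delta+2)})}$, where $\Inf(f)$ is the total influence of $f$.

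The same method shows that Inner Product Modulo 2 requires depth-$\Delta$ circuits of parities of size $2^{\Omega(n^{1/(4\Delta)})}$, even on average. This settles a question of Servedio and Viola, for which the best bounds we know of at depth three and above were at most quadratic. The results extend to circuits whose inputs are $\F_2$-polynomials of degree $d$, with any gadget of degree greater than $d$. The proofs compare powers of two in the minors of a multiplication operator.
\end{abstract}

\section{Introduction}

A lifting theorem turns a lower bound for a function $f$ in a weak model into a lower bound for a composed function $f\circ g$ in a stronger one. A recurring goal is to do this with a gadget $g$ of constant size. Chattopadhyay, Mande, Sanyal and Sherif~\cite{CMSS} achieved this when the stronger model is the parity decision tree (PDT). They showed that parity queries give no advantage over ordinary queries once the gadget has the following property.

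\begin{definition}[\cite{CMSS}]
A function $g:\zone^m\to\zone$ is \emph{$k$-stifled} if, for every set of at most $k$ variables and every $b\in\zone$, some assignment to the other variables makes $g$ identically $b$.
\end{definition}

Their argument follows a single path in a tree and keeps track of the few linear equations on it. It is natural to ask what survives when the tree is replaced by a circuit, which can combine all of its parities at once. The basic model of this kind is $\AC\circ\oplus$, consisting of constant-depth AND/OR circuits above a layer of parity gates. It stands to PDTs as $\AC$ stands to decision trees.

Very little of the theory of $\AC$ has carried over to this model. Random restrictions do not simplify parities. The polynomial method over $\F_2$ cannot distinguish $\AC\circ\oplus$ from $\AC[\oplus]$. As a result, even the simplest composed function has resisted superpolynomial lower bounds. That function is
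\[
\IP_n=\oplus_n\circ\AND_2=x_1y_1\oplus\dots\oplus x_ny_n .
\]

We show that stifled gadgets do lift to this model. The measure that is lifted is total influence, the standard source of lower bounds for $\AC$~\cite{LMN,Bop}. Throughout, the depth $\Delta$ counts only the AND/OR layers. Formal definitions are in Section~\ref{sec:notation}.

\begin{theorem}\label{thm:stifled}
Let $g$ be $1$-stifled and let $f$ be a total Boolean function. Every depth-$\Delta$ circuit of parities computing $f\circ g$ has size at least
\[
2^{\Omega\left(\Inf(f)^{1/(4\Delta+2)}\right)} .
\]
\end{theorem}

This is a consequence of a more general statement. Call a circuit a \emph{$(d,\Delta)$-circuit} if it has $\Delta$ layers of AND/OR gates above a layer of arbitrary $\F_2$-polynomials of degree at most $d$. Write $\deg(g)$ for the degree of $g$ over $\F_2$, and $\W^{\ge L}(f)$ for the Fourier weight of $f$ on levels $L$ and above.

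\begin{theorem}\label{thm:tail}
There is an absolute constant $c$ such that the following holds. Let $\deg(g)>d\ge1$, and let $f$ be a Boolean function of $n$ variables. If $f\circ g$ has a $(d,\Delta)$-circuit of size $s$, then for every $\delta\in(0,1]$,
\[
\W^{\ge L}(f)\le\delta\qquad\text{for}\qquad L=4^d\,(c\log s)^{4\Delta}\log^2(2n/\delta).
\]
\end{theorem}

The condition on the gadget cannot be weakened. If $\deg(g)\le d$, then $\oplus_n\circ g$ is a single bottom gate, while $\oplus_n$ has all its Fourier weight on level $n$. Stifling implies the condition, as we show in Appendix~\ref{app}.

\begin{claim}\label{claim:degree}
If $g$ is $k$-stifled for some $k\ge1$, then $\deg(g)>k$.
\end{claim}

Thus $k$-stifled gadgets lift against circuits over polynomials of degree $k$. When the outer function is Parity we also get an average-case bound. We state it separately because its proof is short and shows the main idea.

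\begin{theorem}\label{thm:average}
There is an absolute constant $c$ such that the following holds. Let $g:\zone^m\to\zone$ have $\deg(g)>d\ge1$, and let $C$ be a $(d,\Delta)$-circuit of size $s$. For uniform $x\in\zone^{mn}$ and every $\eps\in(0,1/2]$,
\[
\Pr\bigl[C(x)=(\oplus_n\circ g)(x)\bigr]\le\frac12+\eps+\frac{d\,2^{m/2}\,(c\log s)^{2\Delta}\log(1/\eps)}{\sqrt n}.
\]
\end{theorem}

\subsection{Consequences for circuit complexity}

Servedio and Viola~\cite{SV} singled out the problem of proving that Inner Product is not in $\AC\circ\oplus$. It is a special case of matrix rigidity, and it also arises in the study of weak pseudorandom functions~\cite{ABGKR}, of preprocessing~\cite{FIKK} and of affine extractors~\cite{HIV}. Theorem~\ref{thm:average} resolves it.

\begin{corollary}\label{cor:ip}
Every depth-$\Delta$ circuit of parities that agrees with $\IP_n$ on $90\%$ of the inputs has size $2^{\Omega(n^{1/(4\Delta)})}$. A circuit of constant depth and polynomial size agrees with $\IP_n$ on at most a $\frac12+\mathrm{polylog}(n)/\sqrt n$ fraction of the inputs.
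\end{corollary}

The size bound is superpolynomial up to depth $\Omega(\log n/\log\log n)$. Its form is the right one, since $\IP_n$ has circuits of size $2^{n^{O(1/\Delta)}}$ without any parity gates. The same theorem shows that constant-depth circuits cannot raise the degree of their input polynomials even by one.

\begin{corollary}\label{cor:hierarchy}
The polynomial $\oplus_n\circ\AND_{d+1}$ has degree $d+1$, and every $(d,\Delta)$-circuit that agrees with it on $90\%$ of the inputs has size at least
\[
2^{\Omega\left((n/(d^22^d))^{1/(4\Delta)}\right)} .
\]
\end{corollary}

For symmetric outer functions, Theorem~\ref{thm:tail} lifts membership in $\AC$ itself.

\begin{corollary}\label{cor:symmetric}
Fix a non-affine gadget $g$, and let $(f_n)$ be a sequence of symmetric functions. Then $(f_n\circ g)$ is in $\AC\circ\oplus$ if and only if $(f_n)$ is in $\AC$.
\end{corollary}

\subsection{Related work}

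\emph{Lifting to models with parities.} Beame and Koroth~\cite{BK} obtained lifting to PDTs with constant-size Indexing independently of~\cite{CMSS}. Later work classified gadgets~\cite{AFS} and treated randomized trees~\cite{PS}. An earlier use of a three-bit gadget to neutralize parities is due to Krause and Pudl\'ak~\cite{KP}, for a threshold gate above parities. In proof complexity, Braun~\cite{Braun} recently proved an exponential lower bound for dag-like resolution over parities, and Pang~\cite{Pang} derived such bounds from polynomial calculus degree.

\emph{Circuits of parities.} Exponential lower bounds for Majority follow from Razborov and Smolensky~\cite{Raz,Smo}, but their method over $\F_2$ says nothing about polynomials of low degree. For $\IP_n$, exponential bounds are known for DNFs of parities~\cite{Juk,CS}. At greater depth, the best bounds we know of are due to Cheraghchi, Grigorescu, Juba, Wimmer and Xie~\cite{CGJWX}. They are nearly quadratic for $\Delta=3$ and slightly superlinear for larger constant $\Delta$.

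\emph{Ideas used here.} We rely on the probabilistic polynomials over $\Z$ of Tarui~\cite{Tar} and Beigel, Reingold and Spielman~\cite{BRS}, with error reduction as in Harsha and Srinivasan~\cite{HS}. Charging each error of an approximation one dimension of a space of functions goes back to Smolensky~\cite{Smo}, and ranks of multiplication maps are used in this way in~\cite{Pang}. Powers of two in Fourier coefficients were studied by Gopalan et al.~\cite{GOSSW}, and approximation modulo $2^k$ by Bhrushundi, Harsha and Srinivasan~\cite{BHS}. Comparing a multiplication operator with the grading by degree, as in Claim~\ref{claim:bigminor}, is a familiar device, and we claim no novelty for it. The new steps are to measure the multiplication operator 2-adically, and to bound the valuation of its minors by their real absolute value.

\section{The rank argument}

Section~\ref{sec:notation} fixes notation and Section~\ref{sec:overview} gives an overview. Sections~\ref{sec:circuit}--\ref{sec:outer} study the matrices associated with a circuit, a gadget and an outer function. Section~\ref{sec:theorems} combines them to prove the theorems.

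\subsection{Notation}\label{sec:notation}

Logarithms are to base two. Gadgets take values in $\zone$. Outer functions and circuit outputs take values in $\{\pm1\}$, with a bit $b$ read as $(-1)^b$. We write $(f\circ g)(x_1,\dots,x_n)=f(g(x_1),\dots,g(x_n))$, where the $x_i$ are disjoint blocks of variables.

\subsubsection{Circuits and complexity measures}

Let $d,\Delta\ge1$. A \emph{$(d,\Delta)$-circuit} has bottom gates that compute $\F_2$-polynomials of degree at most $d$ in the input. Above them are AND and OR gates of unbounded fan-in, with at most $\Delta$ on any path. Negations are free. The \emph{size} is the number of gates, including the bottom ones, and is taken to be at least $2$. A \emph{circuit of parities} is the case $d=1$. Fixing input variables does not increase $d$, $\Delta$ or the size.

For $f:\zone^n\to\{\pm1\}$, write $f(z)=\sum_{S\subseteq[n]}\hat f(S)(-1)^{\sum_{i\in S}z_i}$, and set
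\[
\W^{\ge L}(f)=\sum_{|S|\ge L}\hat f(S)^2,\qquad \Inf(f)=\sum_S|S|\,\hat f(S)^2 .
\]
The second quantity equals the average sensitivity of $f$.

We use the Littlewood--Offord bound of Erd\H os~\cite{Erd}. If $a_1,\dots,a_r$ are nonzero reals and $\xi_1,\dots,\xi_r$ are independent uniform signs, then for every $t$,
\begin{equation}\label{eq:LO}
\Pr\Bigl[\sum_i\xi_ia_i=t\Bigr]\le 2^{-r}\binom{r}{\lfloor r/2\rfloor}\le\frac1{\sqrt{r+1}} .
\end{equation}

\subsubsection{Valuations and multiplication matrices}

Let $\pi=2^{1/d}$ and $K=\mathbb{Q}(\pi)$. Since $X^d-2$ is an Eisenstein polynomial, $K$ has a discrete valuation $v$ with $v(\pi)=1$, $v(2)=d$, and $v(a)=0$ for odd integers $a$. The ring $\Oo=\{a\in K:v(a)\ge0\}$ is a principal ideal domain. For $d=1$, we have $K=\mathbb Q$ and $v$ is the usual exponent of $2$. For a matrix $M$, let $v(M)$ be the least valuation of an entry.

Every invertible matrix $M$ over $K$ has a Smith normal form
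\[
M=U\,\mathrm{diag}(\pi^{a_1},\pi^{a_2},\dots)\,V,
\]
where $U$ and $V$ are invertible over $\Oo$. The multiset of integers $a_i$ is determined by $M$. We call them the \emph{exponents} of $M$. The least exponent is $v(M)$.

Let $P$ be a finite set and $B$ a basis of $K^P$. For $u\in K^P$, let $M_B(u)$ be the matrix of pointwise multiplication by $u$ in the basis $B$. The map $u\mapsto M_B(u)$ is a ring homomorphism, and
\begin{equation}\label{eq:rank}
\rank\,M_B(u)=|\{x\in P:u(x)\ne0\}| .
\end{equation}
For a product function and a product basis, $M_B(u)$ is the tensor product of the individual matrices.

For $I\subseteq[N]$, let $x_I=\prod_{i\in I}x_i$, viewed as a $\zone$-valued function on $\zone^N$. Define
\[
B_N=\{\pi^{|I|}x_I:I\subseteq[N]\},\qquad \Ll_N=\text{the $\Oo$-span of }B_N .
\]
Then $B_N$ is a basis of $K^{\zone^N}$, and $B_{mn}=B_m^{\otimes n}$.

\subsection{Overview of the argument}\label{sec:overview}

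Consider first $d=1$ and $F=\IP_n$, on $N=2n$ bits. Take the Fourier characters as the basis. Multiplication by a function $u$ then has the matrix $(\hat u(S\triangle T))_{T,S}$.

A small circuit agrees, outside a small set $E$, with an integer polynomial $h$ of low degree $D$ in $\zone$-valued parities. The values of $h$ on $E$ may be enormous, but all its Fourier coefficients lie in $2^{-D}\Z$. If the circuit computes $F$, then by~\eqref{eq:rank} the matrix of $F$ differs from that of $h$ by a matrix of rank at most $|E|$.

On the other hand, the matrix of $F$ is $2^{-N/2}$ times the Sylvester--Hadamard matrix, up to signs and permutations. Its exponents are $i-N/2$, with multiplicity $\binom Ni$. For $D\ll\sqrt N$, nearly half of them are below $-D$. A change of rank $|E|$ can remove at most $|E|$ of these exponents. So $E$ must contain nearly half of all inputs. This is the proof of Theorem~\ref{thm:average}.

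For a general outer function $f$ we do not know the exponents, and we work with minors instead. In a suitable basis, the matrix of $f\circ g$ is block triangular. Its diagonal blocks are the Fourier matrices of restrictions of $f$, rescaled so that an entry moving up $j$ levels is divided by $\pi^j$.

Before rescaling, these blocks are orthogonal matrices with dyadic entries. A nonzero minor of such a matrix is a dyadic rational of absolute value at most $1$, so its valuation is at most $0$. After rescaling, a nonzero minor that moves up many levels therefore has very negative valuation. A circuit permits only small minors of this kind, while a heavy Fourier tail produces a large one.

\subsection{The matrix of a circuit}\label{sec:circuit}

\begin{claim}\label{claim:ring}
The set $\Ll_N$ is a ring of $\Oo$-valued functions. Moreover:
\begin{enumerate}
\item If $q$ is an $\F_2$-polynomial of degree at most $d$, then $(-1)^q\in\Ll_N$.
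\item If $u:\zone^N\to\Z$, then $\pi^Nu\in\Ll_N$.
\end{enumerate}
\end{claim}
\begin{proof}
The set $\Ll_N$ contains $1$, and it is closed under products because
\[
\pi^{|I|}x_I\cdot\pi^{|J|}x_J=\pi^{|I\cap J|}\cdot\pi^{|I\cup J|}x_{I\cup J}.
\]
For the first item, $(-1)^q$ is the product of $1-2x_I$ over the monomials $x_I$ of $q$. Each factor lies in $\Ll_N$, since $2x_I=\pi^{d-|I|}\cdot\pi^{|I|}x_I$ and $|I|\le d$. For the second item, the multilinear polynomial of an integer-valued function has integer coefficients and degree at most $N$.
\end{proof}

The next claim is known~\cite{Tar,BRS,HS}. We include a proof in Appendix~\ref{app}, because the integrality of the coefficients is essential here.

\begin{claim}\label{claim:prob}
There is an absolute constant $c_0$ such that the following holds. Consider an AND/OR circuit of depth $\Delta\ge1$ with at most $s$ gates and inputs in total, where $s\ge2$. For every $\eps\in(0,1/2]$ there is a random polynomial with integer coefficients that, on each Boolean input, equals the output bit with probability at least $1-\eps$. Its degree is at most
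\[
D=\bigl\lceil(c_0\log s)^{2\Delta}\log(1/\eps)\bigr\rceil .
\]
\end{claim}

\begin{claim}\label{claim:h}
Let $C$ be a $(d,\Delta)$-circuit of size $s$ on $N$ variables, let $\mu$ be a distribution on $\zone^N$, and let $\eps$ and $D$ be as in Claim~\ref{claim:prob}. There is $h:\zone^N\to\Z$ such that
\[
\Pr_\mu[h\ne C]\le\eps\qquad\text{and}\qquad\pi^{dD}h\in\Ll_N .
\]
\end{claim}
\begin{proof}
Let $q_1,q_2,\dots$ be the bottom gates. Their output bits are $b_i=(1-\psi_i)/2$, where $\psi_i=(-1)^{q_i}$. Apply Claim~\ref{claim:prob} to the circuit above them. By averaging, some fixed integer polynomial $p$ of degree at most $D$ gives the correct output bit with $\mu$-probability at least $1-\eps$.

Put $h=1-2p(b_1,b_2,\dots)$. Then $2^Dh$ is an integer polynomial in the $\psi_i$. By Claim~\ref{claim:ring} it lies in $\Ll_N$, and $2^D=\pi^{dD}$.
\end{proof}

Two facts of linear algebra describe the effect of a change of low rank.

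\begin{claim}\label{claim:smith}
If an invertible matrix $M$ has $e$ exponents smaller than $-a$, and $v(X)\ge-a$, then $\rank(M-X)\ge e$.
\end{claim}
\begin{proof}
Multiplying on either side by a matrix invertible over $\Oo$ preserves ranks and the bound $v(X)\ge-a$. So we may assume that $M$ is in Smith normal form. Take the principal submatrix of $M-X$ on the $e$ positions in question, and divide each row by the corresponding diagonal entry of $M$. The result is congruent to the identity modulo $\pi$, so it is nonsingular.
\end{proof}

\begin{claim}\label{claim:minor}
Let $a,b\ge0$, and suppose that $v(X)\ge-a$ and $v(Y)\ge-b$. Every $r\times r$ minor of $X+Y$ has valuation at least $-ar-b\cdot\rank(Y)$.
\end{claim}
\begin{proof}
Expand the minor by linearity in each column. A determinant with more than $\rank(Y)$ columns from $Y$ vanishes. A determinant with $\ell\le\rank(Y)$ columns from $Y$ has valuation at least $-a(r-\ell)-b\ell$. The valuation of a sum is at least the least valuation of a term.
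\end{proof}

\subsection{The matrix of a gadget}\label{sec:gadget}

The first claim suffices when the outer function is Parity.

\begin{claim}\label{claim:symmetric}
Let $g:\zone^m\to\zone$ have $\deg(g)>d$. The multiset of exponents of $M_{B_m}((-1)^g)$ is symmetric about $0$ and contains a nonzero element.
\end{claim}
\begin{proof}
The matrix is its own inverse, and inversion negates the exponents. This gives the symmetry.

The integer multilinear polynomial of $g$ reduces modulo $2$ to its $\F_2$-polynomial. So it has an odd coefficient on some $x_I$ with $|I|>d$. The coordinate of $(-1)^g=1-2g$ on the basis element $\pi^{|I|}x_I$ therefore has valuation $d-|I|<0$. This coordinate is an entry of the matrix, in the column of the constant function $1$. Hence the least exponent is negative.
\end{proof}

For general outer functions we need a basis adapted to the gadget. We also repeat an input of the gadget so that its two values become equally frequent.

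\begin{claim}\label{claim:basis}
Let $m=d+1$, and let $g:\zone^m\to\zone$ have degree $m$. There are a set $P$ with $|P|\le2^{d+2}$, a map $\sigma:P\to\zone^m$ and a basis $B$ of $K^P$ with the following properties.
\begin{enumerate}
\item For every $u\in\Ll_m$, we have $v(M_B(u\circ\sigma))\ge0$.
\item The matrix $M_B((-1)^{g\circ\sigma})$ is block upper triangular. One diagonal block is
\[
Q=\begin{pmatrix}0&\pi\\ \pi^{-1}&0\end{pmatrix}.
\]
All other diagonal blocks are $1\times1$, with half of them equal to $+1$ and half equal to $-1$.
\end{enumerate}
\end{claim}
\begin{proof}
We first construct an $\Oo$-basis of $\Ll_m$. Put $\chi=(-1)^g$, $b_1=1$ and $b_2=\pi\chi$. Write $g=\sum_Ic_Ix_I$ with integers $c_I$, so that $c_{[m]}$ is odd. Since $2\pi=\pi^m$,
\[
b_2=\pi-\sum_Ic_I\,\pi^{m-|I|}\cdot\pi^{|I|}x_I .
\]
Thus $b_2\in\Ll_m$, and its coordinate on $\pi^mx_{[m]}$ is a unit of $\Oo$. Replacing $\pi^mx_{[m]}$ by $b_2$ in $B_m$ gives another $\Oo$-basis of $\Ll_m$. Consequently, if $W_2$ is the $K$-span of $b_1$ and $b_2$, then $\Ll_m\cap W_2=\Oo b_1+\Oo b_2$. We also have
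\[
\chi b_1=\pi^{-1}b_2,\qquad\chi b_2=\pi b_1 .
\]
So multiplication by $\chi$ preserves $W_2$ and acts on it by $Q$.

Multiplication by $\chi$ is an involution, so it is diagonalizable on the quotient by $W_2$. We can therefore extend $W_2$ to a chain of invariant subspaces
\[
W_2\subset W_3\subset\dots\subset W_{2^m},\qquad\dim W_i=i .
\]
For $i\ge3$, the $\Oo$-module $(\Ll_m\cap W_i)/(\Ll_m\cap W_{i-1})$ is finitely generated, torsion-free and of rank one. Hence it is free. Let $b_i\in\Ll_m\cap W_i$ represent a generator. Then $b_1,\dots,b_{2^m}$ is an $\Oo$-basis of $\Ll_m$. In this basis, multiplication by $\chi$ is block upper triangular, with diagonal blocks $Q$ and $\pm1$.

Now form $P$ from $\zone^m$ by adding copies of one point from the smaller preimage of $g$, until both values of $g$ occur equally often. Then $|P|\le2^{m+1}$. Let $\sigma$ send each element of $P$ to its underlying point. Let $B$ consist of the $b_i$, extended by zero to the new copies, together with the indicator functions of the new copies.

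The first property holds because $\Ll_m$ is a ring of $\Oo$-valued functions. Each new copy contributes one more diagonal block $\pm1$. Finally, multiplication by $\chi\circ\sigma$ has trace zero, and so does $Q$. Hence the blocks $+1$ and $-1$ occur equally often.
\end{proof}

\subsection{The matrix of an outer function}\label{sec:outer}

For $f:\zone^n\to\{\pm1\}$, let $A_f$ be the matrix indexed by subsets of $[n]$ with
\[
A_f[T,S]=\hat f(S\triangle T).
\]
It represents multiplication by a $\pm1$-valued function in an orthonormal basis. It is therefore an orthogonal matrix.

\begin{claim}\label{claim:product}
Every nonzero minor of $A_f$ has valuation at most $0$.
\end{claim}
\begin{proof}
The entries of $A_f$ lie in $2^{-n}\Z$. So the minor equals $2^ew$ for an integer $e$ and an odd integer $w$. Each row of the submatrix has Euclidean norm at most $1$, so Hadamard's inequality gives $|2^ew|\le1$. Hence $e\le0$.
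\end{proof}

\begin{claim}\label{claim:bigminor}
For every integer $j\ge1$, the matrix $A_f$ has a nonsingular square submatrix, possibly empty, of order at least
\[
\frac{2^n\,\W^{\ge4j^2}(f)}{4(n+1)},
\]
in which every row $T$ and every column $S$ satisfy $|T|-|S|\ge j$.
\end{claim}
\begin{proof}
For $0\le k\le n$, let $A_k$ be the submatrix with rows $|T|\ge k+j$ and columns $|S|\le k$. Its operator norm is at most $1$, so its rank is at least its squared Frobenius norm $\|A_k\|_F^2$.

Every pair with $|T|-|S|\ge j$ occurs in $A_{|S|}$. Therefore, for uniform $S\subseteq[n]$,
\[
\sum_{k=0}^n\|A_k\|_F^2\ \ge\ 2^n\sum_U\hat f(U)^2\,\Pr_S\bigl[\,|S\triangle U|-|S|\ge j\,\bigr].
\]
The variable $|S\triangle U|-|S|$ is a sum of $|U|$ independent uniform signs. It takes at most $j$ different values in the open interval $(-j,j)$. If $|U|\ge4j^2$, then by~\eqref{eq:LO} it lies in that interval with probability at most $1/2$. By symmetry it is then at least $j$ with probability at least $1/4$.

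So some $A_k$ has rank at least $2^n\W^{\ge4j^2}(f)/(4(n+1))$. Take a largest nonsingular submatrix of it.
\end{proof}

\subsection{Lifting theorems}\label{sec:theorems}

\begin{proof}[Proof of Theorem~\ref{thm:average}]
Let $N=mn$ and $F=\oplus_n\circ g$. Take $h$ and $D$ from Claim~\ref{claim:h}, applied to the uniform distribution, and put $a=dD$. Since $\Ll_N$ is a ring containing $\pi^ah$, we have $v(M_{B_N}(h))\ge-a$.

The matrix $M_{B_N}(F)$ is the $n$th tensor power of $M_{B_m}((-1)^g)$. Taking the tensor power of a Smith normal form shows that a uniformly random exponent of $M_{B_N}(F)$ is distributed as
\[
Z=Z_1+\dots+Z_n,
\]
where the $Z_i$ are independent uniformly random exponents of $M_{B_m}((-1)^g)$. By~\eqref{eq:rank} and Claim~\ref{claim:smith},
\[
\Pr_x[h(x)\ne F(x)]=2^{-N}\,\rank\bigl(M_{B_N}(F)-M_{B_N}(h)\bigr)\ge\Pr[Z<-a].
\]

By Claim~\ref{claim:symmetric}, each $Z_i$ is symmetric and is nonzero with some probability $q\ge2^{1-m}$. Let $r$ be the number of nonzero $Z_i$. Condition on the absolute values $|Z_i|$ and apply~\eqref{eq:LO}. Using Jensen's inequality and the bound $\mathbb E[1/(r+1)]\le1/((n+1)q)$ for a binomial variable, we obtain
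\[
\Pr[\,|Z|\le a\,]\le(2a+1)\,\mathbb E\Bigl[\frac1{\sqrt{r+1}}\Bigr]\le\frac{2a+1}{\sqrt{nq}} .
\]
By symmetry, $\Pr[Z<-a]\ge\frac12-(a+1)2^{m/2}/\sqrt n$. Since $h$ and $C$ differ with probability at most $\eps$,
\[
\Pr[C=F]\le\frac12+\eps+\frac{(dD+1)2^{m/2}}{\sqrt n}.
\]
Substituting the value of $D$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
\emph{Reducing the gadget.} Choose $d+1$ variables from a monomial of $g$ of largest degree. The iterated $\F_2$-derivative of $g$ in these variables is a nonzero polynomial in the others. So some assignment to the others leaves a function of degree exactly $d+1$. Make this assignment in every block. We may thus assume that $g$ has $m=d+1$ variables and degree $m$.

Let $N=mn$ and $F=f\circ g$. Take $P$, $\sigma$ and $B$ from Claim~\ref{claim:basis}. We view functions on $\zone^N$ as functions on $P^n$ by applying $\sigma$ in every block, and write $M(u)$ for the multiplication matrix in the basis $B^{\otimes n}$. The module $\Ll_N$ is spanned by products of elements of $\Ll_m$, one from each block. By the first property in Claim~\ref{claim:basis},
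\begin{equation}\label{eq:integral}
v(M(u))\ge0\qquad\text{for all }u\in\Ll_N .
\end{equation}

\emph{What the circuit gives.} Set $\eps=\delta/(16(d+1)n^2)$. Take $h$ and $D$ from Claim~\ref{claim:h}, applied to the image of the uniform distribution on $P^n$. Write
\[
M(F)=M(h)+M(F-h).
\]
By~\eqref{eq:integral}, $v(M(h))\ge-dD$. The function $F-h$ is integer-valued, so Claim~\ref{claim:ring} and~\eqref{eq:integral} give $v(M(F-h))\ge-N$. By~\eqref{eq:rank}, $M(F-h)$ has rank at most $\eps|P|^n$. Claim~\ref{claim:minor} now shows that every $r\times r$ minor of $M(F)$ has valuation at least
\begin{equation}\label{eq:lower}
-dDr-N\eps|P|^n .
\end{equation}

\emph{The diagonal blocks.} Let $G=M_B((-1)^{g\circ\sigma})$, and let $\Omega$ index its diagonal blocks in order. The Fourier expansion of $f$ gives
\[
M(F)=\sum_{U\subseteq[n]}\hat f(U)\bigotimes_{i=1}^nG^{[i\in U]},
\]
where $G^1=G$ and $G^0$ is the identity. So $M(F)$ is block upper triangular, with diagonal blocks indexed by $\omega\in\Omega^n$ in lexicographic order.

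Each $\omega$ defines a restriction $f_\omega$ of $f$. The variable $z_i$ stays free if $\omega_i$ indexes $Q$, and is set to $b$ if $\omega_i$ indexes a block $(-1)^b$. Let $n_\omega$ be the number of free variables. The diagonal block at $\omega$ is
\[
\sum_U\widehat{f_\omega}(U)\bigotimes_{i\text{ free}}Q^{[i\in U]},
\]
where $U$ ranges over sets of free variables. Index its rows and columns by such sets as well. Its entry in row $T$ and column $S$ is then
\begin{equation}\label{eq:entry}
\pi^{|S|-|T|}\,A_{f_\omega}[T,S].
\end{equation}

\emph{Choosing a minor.} Put $j=dD+1$. In each diagonal block, choose the rows and columns given by Claim~\ref{claim:bigminor} for $f_\omega$, and let $r_\omega$ be their number. By~\eqref{eq:entry}, the resulting minor is a nonzero minor of $A_{f_\omega}$ multiplied by $\pi^{-e}$, where $e\ge jr_\omega$. By Claim~\ref{claim:product}, its valuation is at most $-jr_\omega$.

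Together, all these rows and columns form a block upper triangular submatrix of $M(F)$ of order $r=\sum_\omega r_\omega$. Its determinant is the product of the chosen minors, so it has valuation at most $-jr$. Comparing with~\eqref{eq:lower} and using $j=dD+1$ gives
\[
r\le N\eps|P|^n .
\]
The lower bound on $r_\omega$ in Claim~\ref{claim:bigminor} now yields
\begin{equation}\label{eq:avg}
\sum_\omega\frac{2^{n_\omega}}{|P|^n}\,\W^{\ge4j^2}(f_\omega)\le4(n+1)N\eps\le\frac\delta2 .
\end{equation}

\emph{Undoing the restriction.} The weights $2^{n_\omega}/|P|^n$ form a product distribution on $\Omega^n$. Under it, each variable is free with probability $p=2/|P|\ge2^{-(d+1)}$. Otherwise it is set to a uniform bit, because the blocks $+1$ and $-1$ are equally frequent.

Conditioned on the set $J$ of free variables, Parseval's identity gives
\[
\mathbb E\bigl[\widehat{f_\omega}(U)^2\bigr]=\sum_{V:\,V\cap J=U}\hat f(V)^2 .
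\]
So the left side of~\eqref{eq:avg} equals
\[
\sum_V\hat f(V)^2\,\Pr\bigl[\mathrm{Bin}(|V|,p)\ge4j^2\bigr].
\]
If $p|V|\ge8j^2$, this probability is at least $1/2$ by Chebyshev's inequality. Therefore
\[
\W^{\ge2^{d+4}j^2}(f)\le\delta .
\]
Finally, $\log(1/\eps)=O(d\log(2n/\delta))$, so
\[
2^{d+4}j^2=O(2^dd^4)\,(c_0\log s)^{4\Delta}\log^2(2n/\delta).
\]
This is at most $L$ when $c$ is a large enough constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stifled}]
We may assume that $f$ is non-constant and depends on all its $n$ variables, by fixing the blocks of any others. Suppose that $f\circ g$ has a depth-$\Delta$ circuit of parities of size $s$.

The non-adaptive lifting theorem of~\cite{CMSS} states that, for a $k$-stifled gadget, computing $f\circ g$ takes at least $k$ times as many non-adaptive parity queries as computing $f$ takes non-adaptive bit queries. The latter number is $n$, and the bottom gates of the circuit determine $f\circ g$. Hence $n\le s$.

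By Claim~\ref{claim:degree}, Theorem~\ref{thm:tail} applies with $d=1$. Taking $\delta=1/n$ gives
\[
\Inf(f)\le L+n\delta\le(c'\log s)^{4\Delta+2}
\]
for an absolute constant $c'$.
\end{proof}

Corollary~\ref{cor:hierarchy} is Theorem~\ref{thm:average} with $g=\AND_{d+1}$ and $\eps=1/4$. The first statement of Corollary~\ref{cor:ip} is the case $d=1$. Its second statement follows by taking $\eps=1/\sqrt n$ instead. Corollary~\ref{cor:symmetric} is proved in Appendix~\ref{app}.

\subsection{Scope of the method}

The circuit enters the proofs only through Claim~\ref{claim:h}. The bounds therefore hold for any model with low-degree probabilistic polynomials over $\Z$ in its bottom gates.

Several natural strengthenings are not proved here. Theorem~\ref{thm:tail} lifts Fourier tails of total functions, rather than $\AC$ size itself. The advantage in Theorem~\ref{thm:average} is inverse polynomial, rather than exponentially small. The argument needs a bound on the power of two in the denominators of $h$, so it does not settle the stronger question of~\cite{SV} about sparse polynomials with arbitrary real coefficients. Finally, it does not address the questions raised in~\cite{CMSS} about lifting to two-party communication and to dag-like resolution over parities.

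\appendix
\section{Deferred proofs}\label{app}

\begin{proof}[Proof of Claim~\ref{claim:degree}]
A stifled function is not constant. Let $x_I$ be a monomial of $g$ of largest degree. It survives every assignment to the variables outside $I$, so no such assignment makes $g$ constant. Since $g$ is $k$-stifled, $|I|>k$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:prob}]
Consider an OR of at most $2s$ bits $u_1,u_2,\dots$. For each $i\in\{0,\dots,\lceil\log 2s\rceil\}$, draw $O(\log s)$ independent sets, each containing every index independently with probability $2^{-i}$. Form the polynomial
\[
1-\prod_J\Bigl(1-\sum_{\ell\in J}u_\ell\Bigr),
\]
where $J$ ranges over all the sets drawn. It has integer coefficients and degree $O(\log^2s)$.

If every bit is $0$, its value is $0$. Suppose instead that $w\ge1$ of the bits are $1$. A set drawn with $i=\lceil\log w\rceil$ contains exactly one of them with probability
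\[
w2^{-i}(1-2^{-i})^{w-1}\ge\frac1{2e}.
\]
If this happens for any set, the value is $1$. So the error probability can be made at most $1/(10s)$.

Negation is the map $u\mapsto1-u$, and AND is handled by De Morgan's law. Compose these polynomials along the circuit, with independent randomness at each gate. By a union bound over the gates, applied to their correct inputs, the error is at most $1/10$. The degree is $O(\log s)^{2\Delta}$.

To reduce the error, substitute an odd number $O(\log(1/\eps))$ of independent copies into the multilinear polynomial for Majority, which has integer coefficients. With probability at least $1-\eps$, more than half of the copies equal the correct bit $b$. Fixing those arguments to $b$ leaves a multilinear polynomial that equals $b$ on all Boolean points, and hence identically. So the result is $b$ whatever values the other copies take.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:symmetric}]
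If $(f_n)$ is in $\AC$, then so is $(f_n\circ g)$, since $g$ is fixed.

Conversely, suppose that $(f_n\circ g)$ has circuits of parities of constant depth and polynomial size. Suppose that $f_n$ takes different values at Hamming weights $k$ and $k+1$, and let $t=\min(k+1,n-k)$. Fix $k+1-t$ variables to $1$ and $n-k-t$ variables to $0$. This leaves a symmetric function $f'$ of $2t-1$ variables that changes value between weights $t-1$ and $t$. Hence
\[
\Inf(f')\ge(2t-1)\binom{2t-2}{t-1}2^{-(2t-2)}=\Omega(\sqrt t).
\]
Since $g$ is not constant, $f'\circ g$ is a restriction of $f_n\circ g$. Theorem~\ref{thm:tail}, with $d=1$ and $\delta=1/n$, gives $\Inf(f')\le\mathrm{polylog}(n)$. So $t\le\mathrm{polylog}(n)$.

It follows that $f_n$ is constant on all weights at distance more than $\mathrm{polylog}(n)$ from both $0$ and $n$. Every sequence of symmetric functions with this property is in $\AC$~\cite{FKPS}.
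\end{proof}

\end{document}
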